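\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Proj}{\operatorname{Proj}}

\begin{document}

\title[Nonliftable Calabi--Yau varieties]
{Nonliftable Calabi--Yau varieties of dimension $O(\sqrt{\log p})$
in every odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{14J32, 14G17, 14D15, 14M25, 11B30}

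\begin{abstract}
I show that there is an absolute constant $c_0$ with the following property:
For every odd prime $p$ and every $n\geq c_0\sqrt{\log p}$, some smooth
projective Calabi--Yau $n$-fold in characteristic $p$ has no formal lifting to
characteristic zero. The examples are anticanonical divisors in toric bundles
over a family of Atiyah's ruled surfaces. The bound on the dimension comes from
a tower of toric varieties and a sum-product estimate in $\FF_p$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. A
\emph{Calabi--Yau $n$-fold} is a smooth proper $n$-dimensional variety $X$ with
$\omega_X\simeq\O_X$ and $H^i(X,\O_X)=0$ for $0<i<n$. Elliptic curves lift to
characteristic zero, and by Deligne \cite{Deligne} so do K3-surfaces. In
dimension three this breaks down: Hirokado \cite{Hirokado} gave a counterexample
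for $p=3$, and Schr\"oer \cite{Schroeer} obtained counterexamples for $p=2$ and
$p=3$ from pencils of supersingular K3-surfaces. Recently Burek, Chmiel, Cynk and
Oczko \cite{BCCO} found a projective one for $p=5$. Among algebraic spaces there
are examples for finitely many further primes \cite{CvS}, \cite{CS}.

To reach all primes one lets the dimension grow. Achinger and Zdanowicz \cite{AZ}
constructed nonliftable Calabi--Yau varieties of dimension $2p$ and $2p+1$ for
each $p\geq5$. R\"ossler and Schr\"oer \cite{RS} gave nonliftable varieties with
trivial dualizing sheaf in each characteristic, again of dimension growing with
$p$. How much growth is necessary? Van der Geer and Katsura
(\cite{GK}, Section 7) asked whether there is a function $f(n)$ such that all
Calabi--Yau $n$-folds lift as soon as $p>f(n)$. My result is the following.

\begin{maintheorem}
There is an absolute constant $c_0$ such that for every algebraically closed field
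$k$ of characteristic $p\geq3$ and every integer $n\geq c_0\sqrt{\log p}$ there is
a smooth projective Calabi--Yau $n$-fold over $k$ having no formal lifting to
characteristic zero.
\end{maintheorem}

Arbitrary ramification is allowed in the liftings. In particular, if $f(n)$
exists then $f(n)\geq\exp(c_1n^2)$ for some $c_1>0$ and all large $n$. For
individual primes the construction can be much more economical. For instance, it
gives an example of dimension $11$ in characteristic $3263443$. I do not know
whether some fixed dimension works for infinitely many primes, so the existence
of $f(n)$ remains open. We shall see that the order $\sqrt{\log p}$ is the best
one that the present construction can give.

The obstruction comes from a classical phenomenon. On the ruled surface attached
to Atiyah's nonsplit extension over an elliptic curve, the anticanonical class is
semiample in characteristic $p$, whereas none of its multiples moves in
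characteristic zero. Zahariuc \cite{Zahariuc} and Koll\'ar \cite{Kollar} used
this phenomenon for other purposes. To turn it into a Calabi--Yau variety I need a
smooth toric variety whose anticanonical polytope has all its vertices at heights
divisible by $p$. The model for these are the weighted projective spaces built
from Sylvester's sequence, used by Esser, Totaro and Wang \cite{ETW}, and the
crepant resolutions of Singh \cite{Singh}. That model serves only special primes.
Short Egyptian fractions \cite{Vose}, \cite{OpenAI} provide weighted projective
spaces for every prime, but these are singular and need not have crepant
resolutions. The new point here is that the relevant identities are needed only
modulo $p$. This leaves enough freedom to keep everything smooth.

Here is an outline. Section \ref{base} introduces a sixfold $B$ fibered in Atiyah
surfaces. In Section \ref{nonlift} I prove that a Calabi--Yau variety suitably
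fibered over $B$ cannot lift, leaving existence aside. Section \ref{bundles}
produces such fibrations from toric varieties with two combinatorial properties.
In Section \ref{towers} these toric varieties are built from sequences of
elementary moves on finite sets of integers, each move costing one dimension.
Section \ref{short} shows that $O(\sqrt{\log p})$ moves suffice, and the last
section puts the pieces together.

\section{A family of Atiyah surfaces}
\label{base}

Throughout, $k$ is algebraically closed of characteristic $p\geq3$. Let
$E\subset\PP^4\times\PP^2$ be a general hypersurface of bidegree $(2,3)$. It is a
smooth fivefold, which we regard as a family of plane cubics $E_y$, $y\in\PP^4$.
Write $y_0,\ldots,y_4$ for the coordinates on $\PP^4$ and $H$ for the pullback of
its hyperplane class. Then $K_E=-3H$.

\begin{lemma}
\label{cohomology}
The space $H^1(E,\O_E(2H))$ is one-dimensional. If $\gamma$ is a generator, then
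for all $i\geq-2$ we have
$$
H^1(E,\O_E(iH))=H^0(\PP^4,\O(i-2))\cdot\gamma,
\qquad H^q(E,\O_E(iH))=0\quad(q\geq2).
$$
\end{lemma}

\proof
Apply the K\"unneth formula to the first two terms of the exact sequence
$0\ra\O(i-2,-3)\ra\O(i,0)\ra\O_E(iH)\ra0$.
\qed

\medskip
Hence the image of $\gamma$ under Frobenius is $\gamma^p=\theta\gamma$ for a form
$\theta(y)$ of degree $2p-2$. Let $D\subset\PP^4$ be the set of points with
singular fiber.

\begin{lemma}
\label{general}
All $E_y$ are reduced curves, and $\gamma$ restricts to a generator of
$H^1(E_y,\O_{E_y})$. The sets $D$ and $V(\theta)$ have dimension at most three, and
their intersection has dimension at most two.
\end{lemma}

\proof
For fixed $y$, the equation of $E_y$ is a surjective linear function of the
equation of $E$. Since $E$ is general, a closed cone of codimension $c$ in the
ten-dimensional space of cubic forms therefore defines a subset of dimension at
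most $4-c$ in $\PP^4$. The forms with a square factor have codimension five, so
they do not occur. Restricting the sequence in the preceding proof to
$\{y\}\times\PP^2$ gives the assertion on $\gamma$.

Consequently $\theta(y)=0$ if and only if Frobenius annihilates
$H^1(E_y,\O_{E_y})$. For a cubic form $g(x_0,x_1,x_2)$ this means that the
coefficient of $(x_0x_1x_2)^{p-1}$ in $g^{p-1}$ vanishes. The singular forms
constitute an irreducible hypersurface, and this coefficient is nonzero for its
member $g=x_0x_1x_2$. The dimension bounds follow.
\qed

\medskip
Let $\Gamma\subset E$ be the locus where $E\ra\PP^4$ is not smooth. It is finite
over $D$, so $\dim\Gamma\leq3$. As $E$ is a hypersurface in $\PP^4\times\PP^2$, the
differential of $E\ra\PP^4$ has rank three along $\Gamma$.

The class $\gamma$ defines an extension
\begin{equation}
\label{extension}
0\lra\O_E(2H)\lra V\lra\O_E\lra0.
\end{equation}
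Set $B=\PP(V)=\Proj\Sym V$, with tautological class $\xi$. This is a smooth
projective sixfold with
$$
-K_B=2\xi+H\qquad\text{and}\qquad H^i(B,\O_B)=0\quad(i>0).
$$
The inclusion in (\ref{extension}) is a section $w$ of $\O_B(\xi-2H)$, whose zero
scheme maps isomorphically onto $E$. On an affine open covering of $E$ choose
local sections $z_i$ of $V$ lifting $1$. Then $z_j-z_i=\gamma_{ij}w$ for a cocycle
representing $\gamma$, and $\gamma_{ij}^p-\theta\gamma_{ij}=f_i-f_j$ for certain
local sections $f_i$ of $\O_E(2pH)$. It follows that the expressions
$$
Z=z_i^p-\theta z_iw^{p-1}+f_iw^p
$$
glue to a global section of $\O_B(p\xi)$. For $j\geq0$ let
$L_j\subset H^0(B,\omega_B^{-j})$ be the span of the sections
$$
Z^iw^{2j-pi}g(y),\qquad 0\leq pi\leq2j,\quad \deg g=j+2(2j-pi).
$$

We shall need the first order behavior of these linear systems. By symmetry it is
enough to work over $y_0\neq0$, where we set $y_0=1$. There are two regions to
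consider.

(i) On the open set $U$ where $w\neq0$, trivialize $\xi$ by $w$. Then $L_j$
consists of polynomials in $y_1,\ldots,y_4,Z$. It always contains $1$, and for
$j\geq p$ it contains $y_1,\ldots,y_4,Z$.

(ii) Near a point with $w=0$, trivialize $\xi$ by $z_i$. Since $p\geq3$ we have
$Z\equiv1$ modulo $w^2$. Modulo $w^2$, the space $L_j$ thus consists of all
polynomials in $y$ of degree at most $j$ if $p\mid j$, of $w$ times all
polynomials of degree at most $j+2$ if $2j\equiv1$ modulo $p$, and of zero
otherwise.

\begin{proposition}
\label{rank}
Let $\Phi=(y_1,\ldots,y_4,Z):U\ra\AA^5$. For $r\leq4$, the locus where $d\Phi$ has
rank at most $r$ has dimension at most $r$.
\end{proposition}

\proof
The differentials $dy_i$ span a space of dimension three over $\Gamma$, and of
dimension four elsewhere. We have $\partial Z/\partial z_i=-\theta$, so $dZ$ is
independent of them where $\theta\neq0$. Hence the rank is always at least three.
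It can equal three only over $\Gamma\cap\{\theta=0\}$, a set of dimension at most
two. This settles $r\leq3$.

The preimages in $U$ of $\Gamma$ and of $D\cap V(\theta)$ have dimension at most
four. Outside of them, the rank can drop only over points
$y\in V(\theta)\smallsetminus D$. On the surface $U_y$ we have $dZ=df_i$, and the
$df_i$ glue to a differential form on $E_y$. If this form were zero, then
$f_i=h_i^p$ and $\gamma_{ij}=h_i-h_j$ on $E_y$, contrary to Lemma \ref{general}.
So the rank drops at most along a curve in $U_y$. These curves sweep out a set of
dimension at most four.
\qed

\section{Nonliftability}
\label{nonlift}

As in \cite{Schroeer}, a \emph{formal lifting to characteristic zero} of a proper
$k$-scheme $X$ is a proper flat formal scheme with closed fiber $X$ over a complete
local noetherian ring $R\supset\ZZ$ with residue field $k$. I use three known
facts.

First, let $f:X\ra X'$ be a morphism of smooth proper varieties with
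$f_*\O_X=\O_{X'}$ and $R^1f_*\O_X=0$. Then every formal lifting of $X$ induces
formal liftings of $X'$ and $f$. Their structure sheaves are the direct images of
those of the infinitesimal thickenings of $X$ (see \cite{CvS}, \cite{LS}).

Second, let $V_0$ be the nonsplit extension of the structure sheaf by itself on an
elliptic curve in characteristic zero. Then $h^0(\Sym^iV_0)=1$ for all $i\geq0$,
by Atiyah (\cite{Atiyah}, Theorems 5 and 9).

Third, let $g:W\ra P$ be a morphism of smooth projective varieties in
characteristic zero with $g_*\O_W=\O_P$ and $K_W\sim0$. Then there is an effective
$\QQ$-divisor $\Delta_P\sim_\QQ-K_P$ for which $(P,\Delta_P)$ is Kawamata log
terminal. In particular, its coefficients are less than one. This is a special
case of Ambro's result \cite{Ambro}, Theorem 0.2.

\begin{theorem}
\label{no lifting}
Let $X$ be a projective Calabi--Yau variety admitting a morphism $f:X\ra B$ with
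$f_*\O_X=\O_B$ and $R^1f_*\O_X=0$. Then $X$ has no formal lifting to
characteristic zero.
\end{theorem}

\proof
Assume that a formal lifting over $R$ exists. Divide $R$ by a prime ideal that is
maximal among those not containing $p$, and normalize. This reduces us to the case
that $R$ is a complete discrete valuation ring whose field of fractions $K$ has
characteristic zero.

By the first fact, the morphisms $X\ra B\ra E$ lift formally. On all three
varieties the groups $H^1(\O)$ and $H^2(\O)$ vanish, so invertible sheaves lift
uniquely. Grothendieck's Existence Theorem yields morphisms
$\mathcal X\ra\mathcal B\ra\mathcal E$ of smooth projective $R$-schemes, and
$\omega_{\mathcal X/R}$ is trivial. By the theorem on formal functions, the direct
image of $\O_{\mathcal X}$ is $\O_{\mathcal B}$.

The direct image of the lifting of $\O_B(\xi)$ is a vector bundle $\mathcal V$ on
$\mathcal E$ lifting $V$, and $\mathcal B=\PP(\mathcal V)$. Lemma \ref{cohomology}
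and (\ref{extension}) give $H^1(E,V(-2H))=0$, so $w$ lifts to a nowhere vanishing
section of $\mathcal V(-2H)$. We obtain an exact sequence
\begin{equation}
\label{lifted}
0\lra\O_{\mathcal E}(2H)\lra\mathcal V\lra\O_{\mathcal E}\lra0
\end{equation}
lifting (\ref{extension}), the cokernel being trivial because its reduction is.
Since $H^1(E,\O_E(H))=0$, the sections $y_i$ lift as well. They define a flat
morphism $\mathcal E\ra\PP^4_R$.

The points of $\PP^4(R)$ with a given reduction are Zariski dense in $\PP^4_K$. By
generic smoothness we can therefore choose $y\in\PP^4(R)$ with reduction outside
$D$, such that $W=\mathcal X_y\otimes\bar K$ is smooth. Its canonical class is
trivial. Moreover, $\mathcal E_y$ is a smooth curve of genus one over $R$. The
restriction of (\ref{lifted}) to it has a class in
$H^1(\mathcal E_y,\O)\simeq R$, whose reduction is nonzero by Lemma
\ref{general}. So the extension is nonsplit over $\bar K$, and
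$P=\mathcal B_y\otimes\bar K$ is Atiyah's surface $\PP(V_0)$.

The morphism $W\ra P$ is surjective with connected fibers. As $W$ and $P$ are
smooth in characteristic zero, the third fact applies and gives a divisor
$\Delta_P$. Let $\sigma\subset P$ be the section $w=0$, so that $-K_P\sim2\sigma$.
By the second fact, $i\sigma$ is the only member of $|i\sigma|$ for each $i\geq0$.
This forces $\Delta_P=2\sigma$, which is impossible.
\qed

\section{Hypersurfaces in toric bundles}
\label{bundles}

We now look for varieties $X$ as in Theorem \ref{no lifting}. Let $M$ be a
lattice. Call a polytope in $M\otimes\RR$ with rational edge directions
\emph{spanning} if each nonempty face $\Theta$, including the polytope itself, has
a vertex at which the primitive edge vectors of $\Theta$ span a subspace of
dimension $\dim\Theta$ in $M/pM$.

Let $F$ be a smooth projective toric variety with character lattice $M$. Rays of a
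fan will be identified with their primitive generators $\rho$. Set
$$
\Delta=\{m\in M\otimes\RR\mid\langle m,\rho\rangle\leq1
\text{ for all rays }\rho\}.
$$
The characters $\chi^{-m}$, $m\in\Delta\cap M$ give a basis of
$H^0(F,\omega_F^{-1})$. I call $F$ \emph{adapted to $p$} if $-K_F$ is nef,
$\Delta$ is spanning, and there is a cocharacter $\nu$ such that the function
$$
j(m)=1-\langle m,\nu\rangle
$$
is a nonnegative multiple of $p$ at every vertex of $\Delta$.

\begin{proposition}
\label{hypersurface}
Suppose that $F$ is adapted to $p$ and has dimension $d\geq3$. Then there is a
projective Calabi--Yau variety $X$ of dimension $d+5$ satisfying the hypothesis of
Theorem \ref{no lifting}.
\end{proposition}

\proof
Let $\GG_m$ act on $F$ through $\nu$, and let $\pi:Y\ra B$ be the $F$-bundle
associated with the $\GG_m$-torsor of $\omega_B^{\pm1}$. It is smooth and
projective. With the appropriate choice of sign,
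$$
\pi_*\omega_Y^{-1}=\bigoplus_{m\in\Delta\cap M}\omega_B^{-j(m)}\chi^{-m}.
$$
Let $X\subset Y$ be the zero scheme of $\sum c_m\chi^{-m}$, where the coefficients
$c_m\in L_{j(m)}$ are general.

The sheaves $\O_B$ and $\O_F$ have no higher cohomology, so neither has $\O_Y$.
Furthermore $R^i\pi_*\omega_Y=0$ for $i<d$. The sequence
$0\ra\omega_Y\ra\O_Y\ra\O_X\ra0$ and Serre duality show that $X$ is connected,
that $H^i(X,\O_X)=0$ for $0<i<d+5$, and that the projection $f:X\ra B$ has
$f_*\O_X=\O_B$ and $R^1f_*\O_X=0$. Adjunction gives $\omega_X\simeq\O_X$. What
requires work is smoothness.

The torus orbits $O\subset F$ stratify $Y$ into smooth subvarieties, which are
products with $O$ locally over $B$. It suffices to see that the restriction of our
section to each stratum has no singular zero. The sections $\chi^{-m}$ not
vanishing on $O$ are indexed by the lattice points of a face
$\Theta\subset\Delta$, say of dimension $\delta$. Choose a vertex $v\in\Theta$ and
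primitive edge vectors $m_1,\ldots,m_\delta$ of $\Theta$ at $v$ that are
independent modulo $p$. Up to a unit, the restricted section is
$$
G=\sum_{m\in\Theta\cap M}c_m\chi^{v-m}.
$$
The characters in this sum come from the $\delta$-dimensional torus $T$ whose
character lattice consists of the elements of $M$ parallel to $\Theta$. The map
$O\ra T$ is smooth, so we may replace $O$ by $T$. The functions $1$ and
$\chi^{-m_i}$ generate the 1-jets at each point of $T$. If $j$ is identically zero
on $\Theta$, then the $c_m$ are constants and we are done. So assume that some
vertex $v'\in\Theta$ has $j(v')\geq p$. We compare the number of linear conditions
imposed on the $c_m$ by a singular zero with the number of parameters on which
these conditions depend.

Consider first region (i) of Section \ref{base}. Here $G$ is pulled back from
$\AA^5\times T$. The available functions include all $\chi^{v-m}$, and the products
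of $\chi^{v-v'}$ with $y_1,\ldots,y_4,Z$. These generate the 1-jets on
$\AA^5\times T$. A singular zero at a point with $\rank d\Phi=r$ therefore imposes
$1+\delta+r$ conditions. For $r\leq4$, such points form a set of dimension at most
$\delta+r$ by Proposition \ref{rank}. For $r=5$, the conditions depend only on the
image point in $\AA^5\times T$, which again has $\delta+r$ parameters. So the
general $G$ has no singular zero in this region.

Now consider the points with $w=0$. Call $m\in\Theta\cap M$ \emph{visible} if
$p\mid j(m)$. I claim that one of the following holds:

\begin{enumerate}
\item[(a)] The vectors $m-v$ with $m$ visible span a subspace of dimension
$\delta$ in $M/pM$.
\item[(b)] They span a subspace of dimension $\delta-1$, and some
$m\in\Theta\cap M$ has $2j(m)\equiv1$ modulo $p$.
\end{enumerate}

If all $\langle m_i,\nu\rangle$ are divisible by $p$, then the points $v+m_i$ give
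(a). Suppose that $\langle m_1,\nu\rangle$ is not divisible by $p$. All vertices
are visible, so each edge with $p\nmid\langle m_i,\nu\rangle$ has lattice length
at least $p$. In particular $j$ assumes every residue on the first edge. For $i>1$
choose $0\leq n_i<p$ with $p\mid\langle m_i+n_im_1,\nu\rangle$. The point
$v+m_i+n_im_1$ lies in $\Theta$: Either $n_i=0$, or it is a convex combination of
the points $v$, $v+pm_i$, $v+pm_1$ of $\Theta$. These points give (b), and the
claim follows.

By the description (ii), the 1-jets of the sections $G$ along $w=0$ come from
polynomials in $y,w$ and the characters of $T$. Among these polynomials are
$\chi^{v-m}$ for visible $m$, the four functions $y_i\chi^{v-v'}$, and in case (b)
a function $w\chi^{v-m}$. In both cases a singular zero imposes at least
$\delta+4$ conditions over $\Gamma$, and at least $\delta+5$ conditions elsewhere.
Points of the first kind form a set of dimension at most $\delta+3$. At points of
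the second kind the map $(y,w)$ is smooth, so the conditions depend only on the
image point in $\AA^4\times T$. Hence the general $G$ has no singular zero with
$w=0$ either.
\qed

\section{Chains and towers of toric varieties}
\label{towers}

Our next task is to find adapted toric varieties of small dimension. A
\emph{chain} is a finite set $C$ of positive integers that contains $1$ and is
totally ordered by divisibility. A \emph{move} starts from two elements $b\leq a$
of $C$ and replaces $C$ by
$$
C'=\{e\in C\mid e\leq a\}\cup\mu C_+.
$$
The positive integer $\mu$ and the subset $C_+\subset C$ are chosen in one of two
ways:

\begin{enumerate}
\item[(I)] $\mu=1+a/b$ and $C_+=\{e\in C\mid e\geq a\}$.
\item[(II)] $\mu\equiv1+a/b$ modulo $p$ with $\mu\leq a/b$, and
$C_+=\{e\in C\mid c\leq e\leq a\}$. Here $c\leq a$ is an element of $C$ for which
$\mu c$ is a multiple of $a$ larger than $a$.
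\end{enumerate}

In both cases $C'$ is a chain, and $\mu C_+$ is the set of its elements larger
than $a$. Call a chain \emph{terminal} if it contains elements $b\leq a$ with
$a/b\equiv-1$ modulo $p$. Let $\ell(p)$ be the least number of moves leading from
$\{1\}$ to a terminal chain; its finiteness will be seen in the next section. Note
that a chain reached in at most $\ell(p)$ moves consists of integers prime to $p$.

\begin{proposition}
\label{adapted}
There are toric varieties adapted to $p$ in every dimension $d\geq\ell(p)+1$.
\end{proposition}

The proof runs through the moves backwards, and needs an intermediate notion. Let
$C$ be a chain of integers prime to $p$. Consider the fan $\Sigma$ of a smooth
projective toric variety with cocharacter lattice $\ZZ^r$, together with an
element $e(\rho)\in C$ for each ray. For $0\leq t\leq\infty$ let $\varphi_t$ be
the function that is linear on each cone and has the values
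$$
\varphi_t(\rho)=
\begin{cases}1/e(\rho)&\text{if }e(\rho)\leq t,\\0&\text{otherwise.}\end{cases}
$$
These functions increase with $t$. We say that $\Sigma$ is \emph{$C$-marked} if
the following hold:

\begin{enumerate}
\item[(M1)] Each $\varphi_t$ is convex. Thus
$\varphi_t(u)=\max_{m\in\Delta_t}\langle m,u\rangle$ for a polytope $\Delta_t$.
\item[(M2)] Some $\nu\in\ZZ^r$ satisfies $\varphi_\infty(\nu)=1$, and
$\langle m,\nu\rangle\equiv1$ modulo $p$ for all vertices $m$ of $\Delta_\infty$.
\item[(M3)] Every Minkowski sum of nonnegative multiples of the $\Delta_t$ is
spanning.
\end{enumerate}

The vertices of $\Delta_t$ are the linear pieces of $\varphi_t$. Since $\Sigma$ is
smooth, they have coordinates in $\ZZ_{(p)}$, so the congruence makes sense. A
$\{1\}$-marked fan defines a toric variety adapted to $p$, with
$\Delta=\Delta_\infty$.

\begin{lemma}
\label{step}
Suppose that $C'$ arises from $C$ by a move, and that both chains are prime to $p$.
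If there is a $C'$-marked fan of dimension $r$, then there is a $C$-marked fan of
dimension $r+1$.
\end{lemma}

\proof
Let $a,b,\mu$ be the data of the move and $\Sigma$ the given fan. Call a ray
\emph{low} if $e(\rho)\leq a$, and \emph{high} otherwise. We write points of
$\RR^r\times\RR$ as $(u,x)$.

\emph{The fan.} Begin with the fan $\Sigma_0$ of the $\PP^1$-bundle having the rays
$(0,\pm1)$ and $\tilde\rho=(\rho,a\varphi_a(\rho))$. The last coordinate of
$\tilde\rho$ is the integer $a/e(\rho)$ if $\rho$ is low, and zero if $\rho$ is
high. List the high rays as $\rho_1,\ldots,\rho_N$ so that the numbers
$e_i=e(\rho_i)$ satisfy $a\mid e_1\mid\ldots\mid e_N$. Let $\varphi^{(i)}$ be the
$\Sigma$-linear function equal to $1/e(\rho)$ on the low rays and on
$\rho_1,\ldots,\rho_i$, and zero on the other rays. Set
$$
\lambda_i(u,x)=x/a-\varphi^{(i)}(u).
$$
These functions are linear on the cones of $\Sigma_0$. The function $\lambda_0$
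vanishes on all $\tilde\rho$, so it does not change sign on any cone.

We now subdivide in $N$ stages. The ray $(0,1)$ and all rays added on the way are
called \emph{upper}. After stage $i$ the following will hold: Each upper ray is
the sum of $(0,1)$ and a nonnegative integral combination of those
$\tilde\rho_1,\ldots,\tilde\rho_i$ that lie in one cone of $\Sigma_0$; the
function $\lambda_i$ is nonnegative on the upper rays; and $\lambda_i$ does not
change sign on any cone.

At the start of stage $i$, the functions $\lambda_i$ and $\lambda_{i-1}$ agree on
all rays except $\tilde\rho_i$, where $\lambda_i=-1/e_i$. The values of
$\lambda_i$ on upper rays are nonnegative integral multiples of $1/e_i$. As long as
$\tilde\rho_i$ spans a cone with an upper ray $\tau$ having $\lambda_i(\tau)>0$,
perform the star subdivision at $\tau+\tilde\rho_i$. The new ray replaces $\tau$
as a neighbor of $\tilde\rho_i$, and its value under $\lambda_i$ is smaller by
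$1/e_i$. So the process stops. Then no cone contains both $\tilde\rho_i$ and a ray
with $\lambda_i>0$. Any ray with $\lambda_i>0$ has $\lambda_{i-1}>0$, and any ray
other than $\tilde\rho_i$ with $\lambda_i<0$ has $\lambda_{i-1}<0$. Hence
$\lambda_i$ does not change sign on any cone.

Each subdivision is the blowing up of a smooth center. So the final fan
$\tilde\Sigma$ is smooth and projective. For $t\geq a$ the function $\varphi_t$ is
one of the $\varphi^{(i)}$, and therefore the convex function
$$
h_t(u,x)=\max\{x/a,\varphi_t(u)\}
$$
is linear on the cones of $\tilde\Sigma$.

\emph{The marking.} We define $\tilde e$ with values in $C$ by the second column of
the following table. The other columns list values on the rays, for
$s\leq a\leq t$.
$$
\begin{array}{c|cccc}
\text{ray}&\tilde e&x&\varphi_s&h_t\\\hline
\text{upper}&a&1&0&1/a\\
(0,-1)&b&-1&0&0\\
\tilde\rho\text{ low}&e(\rho)&a/e(\rho)&\varphi_s(\rho)&1/e(\rho)\\
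\tilde\rho\text{ high}&e(\rho)/\mu&0&0&\varphi_t(\rho)
\end{array}
$$
High rays have $\tilde e\geq a$ for a move of type (I), and $\tilde e>a/\mu\geq b$
for a move of type (II). Set $t'=\max\{a,\mu t\}$. Comparing values on rays, we
find that the functions belonging to $\tilde e$ are
\begin{equation}
\label{formula}
\tilde\varphi_t=
\begin{cases}
\varphi_t&\text{if }t<b,\\
\varphi_t+\mu h_{t'}+(a/b-\mu)h_a-x/b&\text{if }b\leq t<a,\\
\mu h_{t'}+(1+a/b-\mu)h_a-x/b&\text{if }a\leq t.
\end{cases}
\end{equation}
The coefficients of the functions $h$ are nonnegative, except in the middle line
for type (I). In that case no high ray has $e(\rho)\leq\mu t$. So $h_{t'}=h_a$, and
the two terms add up to $(a/b)h_a$. This proves (M1).

For (M2) take $\tilde\nu=(\nu,a)$. Then $h_t(\tilde\nu)=1$ for all $t\geq a$, whence
$\tilde\varphi_\infty(\tilde\nu)=1$. Every linear piece of $h_\infty$ takes a value
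$\equiv1$ at $\tilde\nu$, every linear piece of $h_a$ takes a value in
$\ZZ_{(p)}$, and $p$ divides $1+a/b-\mu$. So every linear piece of
$\tilde\varphi_\infty$ takes a value $\equiv\mu-a/b\equiv1$ modulo $p$.

\emph{The spanning property.} The function $h_t$ is the support function of the
pyramid $\Pi_t$ with base $\Delta_t\times\{0\}$ and apex $(0,1/a)$. By
(\ref{formula}), every polytope occurring in (M3) for $\tilde\Sigma$ is a translate
of a finite sum
$$
(Q\times\{0\})+\sum_t\kappa_t\Pi_t,\qquad\kappa_t>0,
$$
where $Q$ occurs in (M3) for $\Sigma$. Let $\Theta$ be the face on which the linear
form $(u,x)$ is maximal. It is the sum of the corresponding faces of the summands.
Write $\Delta_t^u$ for the face of $\Delta_t$ on which $u$ is maximal. The relevant
face of $\Pi_t$ is the apex if $\varphi_t(u)<x/a$, it is $\Delta_t^u$ if
$\varphi_t(u)>x/a$, and it is the pyramid over $\Delta_t^u$ in case of equality.

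Let $\Theta_0\subset\Theta$ be the face on which the last coordinate is minimal. It
is a translate of a face of $Q+\sum\kappa_t\Delta_t$, the sum running over those
$t$ with $\varphi_t(u)\geq x/a$. So $\Theta_0$ has a vertex $v$ as required in the
definition of spanning. If equality never occurs, then $\Theta=\Theta_0$.
Otherwise, note that the faces $\Delta_t^u$ with $\varphi_t(u)=x/a$ are nested,
because the $\Delta_t$ are. The pyramids over them all lie in the largest one,
whose base is parallel to $\Theta_0$. Hence $\dim\Theta=\dim\Theta_0+1$. Choose an
edge of $\Theta$ at $v$ that is not contained in $\Theta_0$. An edge of a Minkowski
sum is parallel to an edge of a summand, so this one has direction $(-m,1/a)$ for
a vertex $m$ of some $\Delta_t$. As $m$ is $p$-integral and $a$ is prime to $p$, the
last coordinate of its primitive vector is prime to $p$. Modulo $p$, this vector is
thus independent of the edge vectors of $\Theta_0$. This proves (M3).
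\qed

\medskip
\emph{Proof of Proposition \ref{adapted}.}
Take a terminal chain $C$ reached in $\ell(p)$ moves, and $b\leq a$ in $C$ with
$a/b\equiv-1$. The fan of $\PP^1$ with $e(1)=a$ and $e(-1)=b$ is $C$-marked.
Indeed, (M1) and (M3) are clear, and (M2) holds with $\nu=a$ because
$\Delta_\infty=[-1/b,1/a]$. Applying Lemma \ref{step} once for each move, we arrive
at a $\{1\}$-marked fan of dimension $\ell(p)+1$. Such a fan is also
$\{1,2\}$-marked, and $\{1,2\}$ arises from $\{1\}$ by a move. So the lemma allows
us to raise the dimension as often as we like.
\qed

\section{Short sequences of moves}
\label{short}

This section is purely arithmetic. Its goal is the following estimate.

\begin{proposition}
\label{length}
We have $\ell(p)=O(\sqrt{\log p})$, with an absolute implied constant.
\end{proposition}

I use the sum-product estimate of Stevens and de Zeeuw (\cite{SdZ},
Corollary 10): There is an absolute constant $\epsilon>0$ such that every subset
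$A\subset\FF_p$ with $|A|\leq\epsilon p^{5/8}$ satisfies
\begin{equation}
\label{sumproduct}
|A\cdot(A+1)|\geq\epsilon|A|^{6/5}.
\end{equation}

Say that a chain has \emph{cost} at most $s$ if it can be reached from $\{1\}$ in
at most $s$ moves. A positive integer has cost at most $s$ if it is a quotient of
two elements of such a chain. A subset of $\FF_p$ has cost at most $s$ if each of
its elements is the residue of an integer $\geq2p$ of cost at most $s$.

A move of type (I) shows that if $q$ has cost at most $s$, then $q+1$ and $q(q+1)$
have cost at most $s+1$. In particular $\ell(p)\leq p-2$. Moves of type (II) serve
to make the number of available quotients grow exponentially. Define Sylvester
polynomials in $\FF_p[x]$ by
$$
g_i=1+xg_1\cdots g_{i-1},\qquad g_I=\prod_{i\in I}g_i.
$$
Then $g_i$ is monic of degree $2^{i-1}$. So the $g_I$ with
$\emptyset\neq I\subset\{1,\ldots,r\}$ have the distinct degrees
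$1,\ldots,2^r-1$.

\begin{lemma}
\label{doubling}
Let $u\geq2p$ have cost at most $s$, and let $r\geq1$ satisfy $s+r\leq\ell(p)$. Then
there is a chain of cost at most $s+r$ containing an element $a$ and, for each
nonempty $I\subset\{1,\ldots,r\}$, an element $b_I$, such that $a/b_I>p$ and
$a/b_I\equiv g_I(u)$ modulo $p$.
\end{lemma}

\proof
Start with a chain of cost at most $s$ containing $b$ and $c=ub$. We perform $r$
moves of type (II) with these fixed $b$ and $c$. Suppose that the multipliers
$\mu_1,\ldots,\mu_{i-1}$ have been chosen. Their product $W$ is prime to $p$, and
$cW$ belongs to the current chain. Since $u\geq2p$, there is an integer $u'$ with
$p<u'\leq u$ and $u'W\equiv1+uW$ modulo $p$. Take $a=cW$ and $\mu_i=u'W$. Then
$a/b=uW$ and $\mu_ic=u'a$, so this is a move of type (II). By induction
$\mu_i\equiv g_i(u)$, and clearly $\mu_i>p$.

After $r$ moves the chain contains $c\prod_{i\in I}\mu_i$ for every subset $I$. Set
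$a=c\mu_1\cdots\mu_r$ and $b_I=c\prod_{i\notin I}\mu_i$.
\qed

\medskip
For a set $J$ consisting of $r$ distinct nonempty subsets of $\{1,\ldots,r\}$ put
$$
P_J=\prod_{I\in J}(1+g_I)\in\FF_p[x].
$$
These polynomials have degree at most $r2^r$, and there are many of them:

\begin{lemma}
\label{many}
If $r$ exceeds an absolute constant, then there are at least $2^{r^2/4}$ distinct
polynomials $P_J$.
\end{lemma}

\proof
Set $Q_J=\prod_{I\in J}g_I$. The series $P_J/Q_J=\prod_{I\in J}(1+1/g_I)$ in $1/x$
determines $J$. Indeed, given $J\neq J'$, cancel the common factors and look at the
remaining $g_I$ of least degree. On the other hand $Q_J=\prod g_i^{n_i}$ with
$0\leq n_i\leq r$. So the number of distinct $P_J$ is at least
$$
\binom{2^r-1}{r}(r+1)^{-r}\geq\left(\frac{2^r-1}{r(r+1)}\right)^r,
$$
and the assertion follows.
\qed

\medskip
At a given residue $u$ the $P_J$ might take few values. However, they cannot do so
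at all elements of a large set. This allows us to replace a given set by a slightly
smaller one whose elements are cheap to combine, and then to gain size from
(\ref{sumproduct}).

\begin{lemma}
\label{growth}
There is an absolute integer $\sigma_0\geq2$ with the following property. Let
$S\subset\FF_p$ have cost at most $s$ and cardinality $\sigma\geq\sigma_0$, and set
$r=\lceil2\sqrt{\log_2\sigma}\,\rceil$. Then either $\ell(p)\leq s+21r+10$, or
there is a subset of $\FF_p$ of cost at most $s+3r+1$ with at least
$\sigma^{21/20}$ elements.
\end{lemma}

\proof
We may assume $s+r\leq\ell(p)$. All inequalities below hold once $\sigma_0$ is
large; note that $p\geq\sigma_0$. By Lemma \ref{many} we can select $\sigma$
distinct polynomials $P_J$. For $u\in S$, let $n_u$ be the number of ordered pairs
of selected polynomials that agree at $u$. Two distinct ones agree at no more than
$r2^r$ points, so $\sum_u n_u\leq\sigma^2(1+r2^r)$. Fix $u\in S$ with
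$n_u\leq\sigma(1+r2^r)$, and let $A\subset\FF_p$ be the set of values $P_J(u)$. The
Cauchy--Schwarz inequality gives
$$
|A|\geq\frac{\sigma^2}{n_u}\geq\frac{\sigma}{1+r2^r}\geq\sigma^{11/12}.
$$

Apply Lemma \ref{doubling} to a representative of $u$, and call the resulting chain
$C$. The elements of $A$ are represented by the integers
$\prod_{I\in J}(1+a/b_I)$, which exceed $p$. A move of type (I) with the pair
$b_I\leq a$ retains all elements $\leq a$, and multiplies those $\geq a$ by
$1+a/b_I$. Given such representatives $\alpha_1,\ldots,\alpha_N$, we can
therefore pass from $C$ in $Nr$ moves to a chain containing
\begin{equation}
\label{stack}
a,\quad a\alpha_1,\quad a\alpha_1\alpha_2,\quad\ldots,\quad
a\alpha_1\cdots\alpha_N,
\end{equation}
by inserting first the factors of $\alpha_N$, then those of $\alpha_{N-1}$, and so
on.

Suppose that $|A|\leq p^{3/5}$. Given representatives $\alpha,\beta$, form a chain
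containing $a,a\beta,a\beta\alpha$, and make the move of type (I) with the pair
$a\leq a\beta$. The result contains $a\beta$ and $a\beta\alpha(1+\beta)$. Hence
$A\cdot(A+1)$ has cost at most $s+3r+1$. By (\ref{sumproduct}) it has at least
$\epsilon\sigma^{11/10}\geq\sigma^{21/20}$ elements.

Now suppose that $|A|>p^{3/5}$. If $0\in A$, then $C$ is terminal. If
$-1\in A\cdot A$, then $2r$ further moves lead to a terminal chain. So assume that
$\alpha\beta(1+\alpha\beta)\neq0$ for all $\alpha,\beta\in A$. For a nontrivial
multiplicative character $\psi$ of $\FF_p$ put
$$
T_\psi=\sum_{\alpha,\beta\in A}\psi(\alpha\beta(1+\alpha\beta))
=\sum_{\alpha\in A}\psi(\alpha)\sum_{\beta\in A}\psi(\beta)^2
\psi(\alpha+\beta^{-1}).
$$
The sum $\sum_{\alpha\in\FF_p}\psi(\alpha+t)\overline{\psi(\alpha+t')}$ equals
$p-1$ for $t=t'$, and $-1$ otherwise. So Cauchy--Schwarz yields
$|T_\psi|\leq\sqrt p\,|A|$. By orthogonality of characters, the number of solutions
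of
$$
\prod_{i=1}^{10}\alpha_i\beta_i(1+\alpha_i\beta_i)=-1,\qquad
\alpha_i,\beta_i\in A,
$$
is at least $(|A|^{20}-(p-2)p^5|A|^{10})/(p-1)$. This is positive because
$|A|^{10}>p^6$.

Choose representatives for a solution. By (\ref{stack}), $20r$ moves lead from $C$
to a chain containing $a=a_0,a_1,\ldots,a_{10}$ with
$a_i/a_{i-1}=\alpha_i\beta_i$. Make the moves of type (I) with the pairs
$a_{i-1}\leq a_i$, in the order $i=10,\ldots,1$. The final chain contains $a$ and
$a\prod\alpha_i\beta_i(1+\alpha_i\beta_i)$, so it is terminal. Its cost is at most
$s+21r+10$.
\qed

\medskip
\emph{Proof of Proposition \ref{length}.}
Since $\ell(p)\leq p-2$, we may assume $p\geq\sigma_0$. Iterating
$q\mapsto q(q+1)$ from $q=1$, we get an integer $q\geq2p$ of cost at most
$\log_2\log_2(2p)+2$. The residues of $q,q+1,\ldots,q+\sigma_0-1$ form a set of
cardinality $\sigma_0$ and cost at most $\log_2\log_2(2p)+\sigma_0+1$.

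Starting from this set, apply Lemma \ref{growth} repeatedly. We obtain sets whose
cardinalities $\sigma_i\leq p$ satisfy
$\log\sigma_{i+1}\geq\frac{21}{20}\log\sigma_i$, until the first alternative of the
lemma occurs. The $i$-th application adds $O(\sqrt{\log\sigma_i})$ to the cost.
These square roots grow at least geometrically and are bounded by $\sqrt{\log p}$,
so their sum is $O(\sqrt{\log p})$.
\qed

\section{The dimension of the examples}
\label{conclusion}

We come to the theorem of the introduction, in a more precise form.

\begin{theorem}
\label{main}
Let $k$ be algebraically closed of characteristic $p\geq3$. For every
$n\geq\max\{8,\ell(p)+6\}$ there is a smooth projective Calabi--Yau $n$-fold over
$k$ having no formal lifting to characteristic zero. In particular this holds for
all $n\geq c_0\sqrt{\log p}$, where $c_0$ is an absolute constant.
\end{theorem}

\proof
Proposition \ref{adapted} gives a toric variety adapted to $p$ of dimension
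$n-5\geq3$. Proposition \ref{hypersurface} turns it into a projective Calabi--Yau
$n$-fold, which does not lift by Theorem \ref{no lifting}. The last assertion
follows from Proposition \ref{length}.
\qed

\medskip
For example, five moves of type (I) lead to $\{1,2,6,42,1806,3263442\}$. This chain
is terminal for the prime $p=3263443$, so here the theorem applies to all
$n\geq11$. Most primes behave differently:

\begin{proposition}
\label{sharp}
The number of odd primes with $\ell(p)\leq s$ is at most $2^{O(s^2)}$. Hence there
is a constant $c_2>0$ such that $\ell(p)\geq c_2\sqrt{\log p}$ for all primes
outside a set of density zero.
\end{proposition}

\proof
A chain reached in $i$ moves has at most $2^i$ elements. For a shortest sequence
leading to a terminal chain, record the types of the moves, the positions of
$a,b,c$ in the successive chains, and the positions of the terminal pair. There are
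$2^{O(s^2)}$ records of length at most $s$. Given a record, repeat its moves
formally on lists of positive rational numbers, always with the exact multiplier
$1+a/b$. If the record belongs to $p$, these rational numbers are $p$-adic units
congruent to the elements of the actual chains. So $p$ divides the numerator of the
positive rational number $1+a/b$ formed from the terminal pair, which depends only
on the record. This numerator has $2^{O(s)}$ digits, because each move multiplies
the maximal number of digits by at most a constant. It therefore has $2^{O(s)}$
prime factors, and the first assertion follows. The second follows by comparison
with the number of primes below a given bound.
\qed

\begin{remark}
Proposition \ref{sharp} limits the construction and not the phenomenon. The
geometric arguments of Sections \ref{nonlift} and \ref{bundles} cost only five
dimensions, independently of $p$. So any better bound for the dimension of toric
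varieties adapted to $p$ would improve Theorem \ref{main} at once. In view of
\cite{OpenAI} it is natural to ask whether dimension $O(\log\log p)$ can be
reached. I have not been able to decide this.
\end{remark}

\end{document}
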